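\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\def\af{\mathfrak{a}}
\def\bb{\mathfrak{b}}
\def\cf{\mathfrak{c}}
\def\df{\mathfrak{d}}
\def\gf{\mathfrak{g}}
\def\hf{\mathfrak{h}}
\def\kf{\mathfrak{k}}
\def\lf{\mathfrak{l}}
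\def\mf{\mathfrak{m}}
\def\nf{\mathfrak{n}}
\def\qf{\mathfrak{q}}
\def\sfr{\mathfrak{s}}
\def\uf{\mathfrak{u}}
\def\vf{\mathfrak{v}}
\def\U{\mathcal{U}}
\def\W{\mathcal{W}}
\def\Zc{\mathcal{Z}}
\def\Pc{\mathcal{P}}
\def\Dc{\mathcal{D}}
\def\Mc{\mathcal{M}}
\def\e{\epsilon}
\def\bw{\mathbf{w}}

\title[Sharp bounds for matrix coefficients]
{Sharp bounds and automatic continuity for matrix coefficients on real spherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E46, 22F30, 53C35}
\keywords{Matrix coefficient, real spherical space, Harish-Chandra module, automatic continuity}

\begin{document}

\begin{abstract}
Let $Z=G/H$ be a real spherical space. We show that the generalized matrix coefficients of all smooth vectors in a Casselman--Wallach representation are dominated pointwise on $Z$ by those of finitely many $K$-finite vectors, and we determine this optimal majorant up to constant factors. For reductive $H$, stable under the Cartan involution, we prove that every $\hf$-invariant functional on a Harish-Chandra module is continuous, so that the bounds need no continuity hypothesis. For non-reductive $H$, automatic continuity can fail for every choice of $K$.
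\end{abstract}

\maketitle

\section{Introduction}

A linear functional $\eta$ on a representation of a group $G$, if fixed by a subgroup $H$, turns each vector $v$ into a function
$$m_{v,\eta}(gH)=\eta(g^{-1}v)$$
on $Z=G/H$. We determine the size of these functions when $G$ and $H$ are real algebraic, $G$ is reductive, and $Z$ is \emph{real spherical}, which means that a minimal parabolic subgroup $P=MAN$ has an open orbit on $Z$. The representation is the Casselman--Wallach globalization $V^\infty$ of a Harish-Chandra module $V$ for $(\gf,K)$. Its continuous dual is denoted by $V^{-\infty}$.

For $H$ reductive and $PH$ open, Kr\"otz, Sayag and Schlichtkrull \cite[Thm.~3.2]{KSS} proved that
\begin{equation}\label{old}
|m_{v,\eta}(a)|\le C_v\, a^{\Lambda_V}(1+\|\log a\|)^{d_V}\qquad(a\in\overline{A^+})
\end{equation}
for $v\in V$ and $\eta\in(V^{-\infty})^H$. They obtained a global bound, with a continuous norm of $v\in V^\infty$ in place of $C_v$, if finitely many such chambers cover $K\backslash Z$ and there are enough finite dimensional $H$-spherical representations \cite[Thm.~5.11]{KSS}.

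Our first result, Theorem \ref{domination}, holds on every real spherical space, whether $H$ is reductive or not. There are $v_1,\dots,v_k\in V$ and a continuous norm $q$ on $V^\infty$ such that
\begin{equation}\label{I1}
|m_{v,\eta}(z)|\le q(v)\,\bw_\eta(z),\qquad \bw_\eta(z):=\sum_{i=1}^k|m_{v_i,\eta}(z)|,
\end{equation}
for all $v\in V^\infty$, $\eta\in(V^{-\infty})^H$ and $z\in Z$. This cannot be improved, since a function that bounds each $K$-finite coefficient up to a constant also bounds $\bw_\eta$.

The second result, Theorem \ref{exact}, computes the majorant. In the polar decomposition $Z=\Omega A_Z^-\W\cdot z_0$ of \cite{KKSS1}, with $\Omega$ compact and $\W$ finite,
\begin{equation}\label{I2}
\bw_\eta(\omega aw\cdot z_0)\asymp\sum_{\lambda}a^{\re\lambda}\sum_p|p(\log a)|.
\end{equation}
Here $-\lambda$ runs through the finitely many weights of $V/\bar\nf V$, and $p$ through a basis of the polynomials that accompany $a^\lambda$ in the expansions of the coefficients at infinity. The estimate is two-sided and holds up to the walls of $A_Z^-$.

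The third result, Theorem \ref{AC}, removes the hypothesis that $\eta$ is continuous. If $H$ is stable under the Cartan involution, as in \cite{KSS}, then
\begin{equation}\label{I3}
(V^*)^\hf=(V^{-\infty})^\hf ,
\end{equation}
where $V^*$ is the algebraic dual. Thus \eqref{I1} and \eqref{I2} apply to every $\hf$-invariant functional on $V$, and to every $K$-finite, $\Zc(\gf)$-finite function on $Z$. The equality \eqref{I3} is the automatic continuity conjecture, which is attributed to Casselman and formulated for real spherical subalgebras in \cite{AGKL}; see also \cite[Sect.~11.2]{BK}. Reductivity cannot be omitted: in Example \ref{counter}, \eqref{I3} fails for every choice of $K$.

We turn to earlier work and to the methods. For symmetric spaces, \eqref{old} is due to van den Ban \cite{Ban}, and \eqref{I3} to van den Ban, Brylinski and Delorme \cite{BaD,BrD}. Global bounds on wave-front spaces appear in \cite{KKSS2}. The closest predecessor of \eqref{I1} and \eqref{I2} is the work of Knop, Kr\"otz and Schlichtkrull \cite{KKS}. They expand the coefficients on $A_Z^-$ and attach a leading exponent to $(V,\eta)$. From comparison theorems they derive optimal upper and lower bounds, provided $Z$ is absolutely spherical or wave-front. We use the differential equations of \cite{KS,KKS}, which are valid only deep in $A_Z^-$, and reach the rest of $Z$ by propagation of smallness. This requires no condition on $Z$.

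Automatic continuity for reductive $H$ beyond the symmetric case is recorded as open in \cite{KKS,Li1,Li2}. For absolutely spherical spaces, Li \cite{Li1} proved that the relevant $D$-modules are regular holonomic, and deduced growth estimates for globally defined solutions. An algebraic functional, however, yields only a formal power series at the base point, and one must show that it converges and meets no singularity on $Z$. Our key observation, Proposition \ref{nonchar}, is that the boundaries of the tubes around $K\cdot z_0$ are non-characteristic in a strong sense, uniformly up to infinity. Its proof combines the Kempf--Ness theorem with convexity in non-positive curvature.

We do not treat uniformity in $V$, nor the comparison of homology in higher degrees. For the latter see \cite{Li2}, and \cite{XY} for the case of parabolic nilradicals.

\section{Real spherical spaces}

\subsection{Notation}
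Let $G$ be an open subgroup of the real points of a connected reductive algebraic group, and $K$ a maximal compact subgroup. We realize $G$ in $\GL(n,\R)$, $n\ge2$, so that the Cartan involution is $\theta(g)={}^tg^{-1}$, and write $\gf=\kf+\sfr$. The symbol $\perp$ refers to $\kappa(X,Y)=\tr XY$, and $\|X\|^2=\tr XX^*$. The common zeros of
$$\chi_j(X)=\tr X^j\qquad(1\le j\le n)$$
are the nilpotent matrices. We identify $\gf$ with $\gf^*$ by $\kappa$, and let $u_j$ be the symmetrization of $\chi_j$. It lies in the center $\Zc(\gf)$ of $\U(\gf)$.

For $g=k\exp X$ with $k\in K$ and $X\in\sfr$, put $|g|=\|X\|$. This is the distance by which $g$ moves the origin $o$ of $G/K$, so it is symmetric and subadditive. We use the same notation for $\GL(n,\C)$.

Let $H\subset G$ be a closed subgroup with algebraic Lie algebra. Our results depend only on $\hf$, so we take $H$ connected. We put $Z=G/H$ and $z_0=H$, and assume throughout that $PH$ is open for some minimal parabolic subgroup $P$.

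\subsection{The polar decomposition}
We recall the following from \cite[Sect.~2.3, Thm.~5.13]{KKSS1} and \cite[Sects.~2, 3]{KKS}. There are a parabolic subgroup $Q=LU\supset P$ and a decomposition $P=MAN$ with $MA\subset L$, not necessarily adapted to $K$, such that $\lf_H=\lf\cap\hf$ contains all non-compact simple ideals of $\lf$. There are orthogonal decompositions
$$\lf=\lf_H\oplus\df,\qquad\df=\af_Z\oplus\mf_Z,$$
with $\af_Z\subset\af$ central in $\lf$ and $\mf_Z\subset\mf$. Let $\bar\uf\subset\bar\nf$ be opposite to $\uf\subset\nf$. For $T\in\Hom(\bar\uf,\df+\uf)$ put
$$\hf(T)=\lf_H\oplus\{Y+TY\mid Y\in\bar\uf\}.$$
The spherical roots form a linearly independent set $S\subset\af_Z^*$. For $a\in A_Z=\exp\af_Z$ put $x(a)=(a^\sigma)_{\sigma\in S}$. The sets
$$A_\e=\{a\in A_Z\mid a^\sigma\le\e\text{ for all }\sigma\in S\}$$
are translates of the compression cone $A_Z^-=A_1$. There is a finite set $\W\subset G$ with the following properties.
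\begin{enumerate}
\item[(Z1)] For $w\in\W$ there is a polynomial map $T_w\colon\R^S\to\Hom(\bar\uf,\df+\uf)$ with $T_w(0)=0$ and $\Ad(aw)\hf=\hf(T_w(x(a)))$ for $a\in A_Z$.
\item[(Z2)] For each $\e>0$ there is a compact set $\Omega\subset G$ with $G=\Omega A_\e\W H$.
\item[(Z3)] For each compact set $B\subset G$, the difference $\log a-\log a'$ is bounded for $a,a'\in A_Z^-$ such that $a'\W\cdot z_0$ meets $Ba\W\cdot z_0$.
\end{enumerate}
The last one is \cite[Prop.~3.2]{KKSS2}.

Define a pseudometric on $Z$ by $d(z,z')=\min\{|g|\mid gz=z'\}$. If $g=k\exp X$ attains the minimum, then $\exp(tX)z$, $0\le t\le1$, is a minimizing path from $z$ to a point at distance zero from $z'$. Divide it into steps of length at most $1$ and apply (Z2) and (Z3) to the division points. This gives
\begin{equation}\label{qi}
\|\log a-\log a'\|\le C\big(1+d(aw\cdot z_0,a'w\cdot z_0)\big)\qquad(a,a'\in A_Z^-,\ w\in\W).
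\end{equation}

\section{Sharp bounds for generalized matrix coefficients}\label{bounds}

Let $V$ be a Harish-Chandra module. Choose a finite dimensional generating subspace $V_0$ stable under $K$ and $\Zc(\gf)$. The spaces $V_j=\U_j(\gf)V_0$ have the same properties. Let $E$ be one of them, with a $K$-invariant norm.

To a $(\gf,K)$-map $v\mapsto m_v$ from $V$ to the left regular representation on $C^\infty(G)$ we attach the function $F\colon G\to E^*$, $F(g)(v)=m_v(g)$. Then $\|F\|$ is left $K$-invariant, and
\begin{equation}\label{system}
L_uF=F\circ u\qquad(u\in\Zc(\gf)+\U(\kf)).
\end{equation}
This applies to the sum of squares $\Delta$ of an orthonormal basis of $\gf$. Thus $F$ solves an elliptic system with analytic coefficients which is invariant under right translations. In particular, $F$ is analytic.

We shall use propagation of smallness for such systems \cite{John}. Given a neighborhood $B$ of $1$ and $r>0$, there are $C>0$ and $0<\alpha<1$, independent of $F$, such that
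\begin{equation}\label{three}
\sup_{|g|\le r}\|F(g)\|\le C\Big(\sup_B\|F\|\Big)^\alpha\Big(\sup_{|g|\le r+1}\|F(g)\|\Big)^{1-\alpha}.
\end{equation}
Indeed, we may restrict to the identity component. Solutions extend holomorphically, with bounds, to a fixed complex neighborhood of $\{|g|\le r\}$, where the two-constants theorem applies.

The next lemma is the globalization argument of \cite[Thm.~5.8]{KSS}.

\begin{lemma}\label{CW}
For each $\tau>0$ there is a continuous norm $q$ on $V^\infty$ such that, for all maps $m$ as above and all $v\in V$,
$$|m_v(1)|\le q(v)\sup_{g\in G}e^{-\tau|g|}\|F(g)\|.$$
\end{lemma}

\begin{proof}
Let $I$ be the set of maps for which the supremum is at most $1$. The families $(f_i)_{i\in I}$ in $C^\infty(G)$ with $\sup_{i,g}e^{-\tau|g|}|L_uf_i(g)|<\infty$ for all $u\in\U(\gf)$ form a smooth Fr\'echet representation of moderate growth. By interior elliptic estimates, $v\mapsto(m_v)_{m\in I}$ maps $V$ into it. By the Casselman--Wallach theorem (\cite[Thm.~11.6.7]{W}, \cite{BK}), this map extends continuously to $V^\infty$.
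\end{proof}

\begin{theorem}\label{domination}
Let $Z$ be real spherical and $V$ a Harish-Chandra module. There are $v_1,\dots,v_k\in V$ and a continuous norm $q$ on $V^\infty$ such that, with $\bw_\eta=\sum_i|m_{v_i,\eta}|$,
$$|m_{v,\eta}(z)|\le q(v)\,\bw_\eta(z)$$
for all $v\in V^\infty$, $\eta\in(V^{-\infty})^H$ and $z\in Z$.
\end{theorem}

\begin{rmk}\label{weight}
Taking $v=g^{-1}v_i$ gives the Harnack inequality $\bw_\eta(gz)\le Ce^{C|g|}\bw_\eta(z)$. So for $\eta\ne0$ the function $\bw_\eta$ is a weight in the sense of \cite{KSS}. Moreover, any bound for $K$-finite vectors on any subset of $Z$, for instance \eqref{old}, extends to smooth vectors with a continuous norm as the constant.
\end{rmk}

\subsection{Equations deep in the cone}
As in \cite{KS,KKS}, we start from a perturbation of the Casselman--Osborne lemma.

\begin{lemma}\label{CO}
There is $j_0$ such that the following holds for each $j\ge j_0$. For all linear maps $\iota\colon\bar\nf\to\gf_\C$ near the inclusion there are linear maps $R_j(\iota)\colon V_{j+1}\to V_j$, holomorphic in $\iota$, with $v-R_j(\iota)v\in\iota(\bar\nf)V_j$.
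\end{lemma}

\begin{proof}
The finitely generated $S(\gf)$-module $\operatorname{gr}V$ is killed by $\kf$ and by the $\chi_j$. Hence $\operatorname{gr}V/\bar\nf\operatorname{gr}V$ is supported on the nilpotent elements of $(\sfr\cap\bar\nf^\perp)_\C$. Since $\bar\nf^\perp$ is a minimal parabolic subalgebra, $\sfr\cap\bar\nf^\perp$ is abelian, and the support is contained in $\{0\}$. Therefore $V_{j+1}=V_j+\bar\nf V_j$ for large $j$. The map
$$V_j\oplus(\bar\nf\otimes V_j)\to V_{j+1},\qquad(v,Y\otimes v')\mapsto v+\iota(Y)v',$$
is then surjective for $\iota$ near the inclusion, with a holomorphic right inverse.
\end{proof}

For the rest of this section let $E=V_{j_0}$. For $\eta\in(V^{-\infty})^H$ let $F\colon Z\to E^*$ be attached to $v\mapsto m_{v,\eta}$, and put $\Phi=\Phi_\eta=\|F\|$.

Extend $T_w(x)$ to $\bar\nf$ by zero on $\bar\nf\cap\lf\subset\lf_H$. By (Z1), the map $\iota=\Ad(g)\circ(1+T_w(x(a)))$ takes values in the isotropy algebra of $z=gaw\cdot z_0$. Hence, for $g$ near $1$ and $x(a)$ small,
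\begin{equation}\label{reduce}
m_{v,\eta}(z)=m_{R_j(\iota)v,\eta}(z)\qquad(v\in V_{j+1}).
\end{equation}
For $j=j_0$ this expresses the first derivatives of $F$ at $z$ through $F(z)$. We obtain $0<\e<1/3$ and a neighborhood $B$ of $1$, independent of $\eta$, with two properties. First, by Gronwall's inequality,
\begin{equation}\label{local}
\Phi(gz)\le C\Phi(z)\qquad(g\in B,\ z\in Z'),\qquad Z':=A_\e\W\cdot z_0.
\end{equation}
Second, for each $w\in\W$ the function $f(X)=F(\exp(X)w\cdot z_0)$ on $\log A_{3\e}$ satisfies
\begin{equation}\label{ODE}
\partial_Yf=\Gamma_Y(x)f\qquad(Y\in\af_Z),\qquad x=(e^{\sigma(X)})_{\sigma\in S},
\end{equation}
where $\Gamma_Y$ is holomorphic and bounded on the polydisc $|x_\sigma|<3\e$ and independent of $\eta$.

By \eqref{local} and analyticity, $\Phi$ has no zero on $Z'$ unless $\eta=0$. In particular $(V^{-\infty})^H$ is finite dimensional. Since $V^\infty$ has moderate growth, there is a single $\tau_0$ with $\Phi_\eta(z)\le C_\eta e^{\tau_0d(z_0,z)}$ for all $\eta$.

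\subsection{Proof of Theorem \ref{domination}}
Let $\eta\ne0$ and $\phi=\log\Phi$. All constants below are independent of $\eta$. By \eqref{ODE} and \eqref{qi} there is $c$ such that, for each $w\in\W$,
\begin{equation}\label{lip}
|\phi(z)-\phi(z')|\le c(1+d(z,z'))\qquad(z,z'\in A_\e w\cdot z_0).
\end{equation}
Fix $\tau>\max(c,\tau_0)$ and put
$$\hat\phi(z)=\max_{y\in Z}\big(\phi(y)-\tau d(y,z)\big),\qquad\delta=\hat\phi-\phi\ge0.$$
The maximum exists because $\tau>\tau_0$, and $\hat\phi$ is $\tau$-Lipschitz. We claim that $\delta$ is bounded on $Z'$.

By (Z2) there is $R\ge1$ such that every point of $Z$ is within distance $R$ of a point of $Z'$. Let $z\in Z'$ and $z'\in Z$ with $d(z,z')\le3R$. By \eqref{three} and \eqref{local},
$$\phi(z')\le C+\alpha\phi(z)+(1-\alpha)\big(\hat\phi(z)+\tau(3R+1)\big).$$
Since $\hat\phi(z')\ge\hat\phi(z)-3R\tau$, this gives
\begin{equation}\label{step}
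\delta(z)\le C(1+\delta(z')).
\end{equation}

Now let $z\in Z'$, and let $y$ attain the maximum in $\hat\phi(z)$. Choose consecutive points $y=y_1,\dots,y_m=z$ on a minimizing path, with $d(y_i,y_{i+1})\le R$. Choose $z_i\in A_\e w_i\cdot z_0$ with $w_i\in\W$, $d(y_i,z_i)\le R$ and $z_m=z$. We have
$$\hat\phi(y_i)=\phi(y)-\tau d(y,y_i),$$
where $\ge$ is the definition and $\le$ follows from $\hat\phi(y_i)\le\hat\phi(z)+\tau d(y_i,z)$. In particular $\delta(y)=0$. So \eqref{step} gives
$$\delta(z_1)\le C,\qquad\delta(z_{i+1})\le C(1+\delta(z_i)).$$
If $i<j$ and $w_i=w_j$, then \eqref{lip} gives
$$\delta(z_j)-\delta(z_i)\le-\tau d(y_i,y_j)+2R\tau+c\big(1+2R+d(y_i,y_j)\big)\le C.$$
Start at $i=1$, jump to the last index with the same $w_i$, move on by one, and repeat. After at most $|\W|$ jumps we arrive at $m$. Hence $\delta(z)\le C$, as claimed. In other words,
$$\Phi(gz)\le Ce^{\tau|g|}\Phi(z)\qquad(g\in G,\ z\in Z').$$

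By Lemma \ref{CW}, the functionals $v\mapsto m_{v,\eta}(z)/\Phi_\eta(z)$, for $z\in Z'$ and $\eta\ne0$, are therefore equicontinuous on $V^\infty$. Their weak$^*$ closure $\mathcal B$ is compact. It does not contain $0$, because all restrictions to $E$ have norm $1$. Let $\Omega$ be as in (Z2). Then $\Omega\mathcal B\subset V^{-\infty}\setminus\{0\}$ is also equicontinuous and weak$^*$ compact. As $V$ is dense in $V^\infty$, there are a continuous norm $q$ and $v_1,\dots,v_k\in V$ with
$$|\beta(v)|\le q(v),\qquad\sum_i|\beta(v_i)|\ge1\qquad(\beta\in\Omega\mathcal B).$$
For $\omega\in\Omega$ and $z\in Z'$ we conclude that
\begin{equation}\label{sandwich}
|m_{v,\eta}(\omega z)|\le q(v)\Phi_\eta(z),\qquad \Phi_\eta(z)\le\bw_\eta(\omega z).
\end{equation}
Since $Z=\Omega Z'$, the theorem follows. \qed

\subsection{The order of magnitude}
Fix $\eta\in(V^{-\infty})^H$ and $w\in\W$. For $v\in V$ and $x(a)$ small there is a unique convergent expansion
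\begin{equation}\label{expansion}
m_{v,\eta}(aw\cdot z_0)=\sum_{\lambda\in\Theta+\N_0S}a^\lambda p_\lambda(v;\log a),
\end{equation}
with a finite set $\Theta\subset\af_{Z,\C}^*$ and polynomials $p_\lambda(v;\cdot)$ of bounded degree \cite{KS,KKS}. Its existence is reproved below. Let $\Pc_\lambda$ be the finite dimensional space $\{p_\lambda(v;\cdot)\mid v\in V\}$, and choose a basis $\mathcal B_\lambda$ of it. Let $\mathcal E_V$ be the finite set of $\lambda$ such that $-\lambda$ is a weight of $\af_Z$ on $V/\bar\nf V$.

\begin{theorem}\label{exact}
For every compact set $\Omega\subset G$ one has
$$\bw_\eta(\omega aw\cdot z_0)\asymp\mathbf e(a):=\sum_{\lambda\in\mathcal E_V}a^{\re\lambda}\sum_{p\in\mathcal B_\lambda}|p(\log a)|\qquad(\omega\in\Omega,\ a\in A_Z^-).$$
\end{theorem}

The main point is that the terms in the expansion of the vector valued function $f$ of \eqref{ODE} cannot cancel.

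\begin{lemma}\label{nocancel}
On $\log A_\e$ one has $f=\sum_{\lambda\in\Theta+\N_0S}f_\lambda$, where $\Theta$ is finite and the $e^{-\lambda}f_\lambda$ are polynomials of bounded degree. Moreover $\|f_\lambda(X)\|\le c_\lambda\|f(X)\|$, with constants satisfying $\sum_\lambda c_\lambda<\infty$.
\end{lemma}

\begin{proof}
We begin with the monodromy argument of \cite[Appendix]{CM}. Integration of \eqref{ODE} along segments extends $f$ to a holomorphic solution on the convex tube $\{X\in\af_{Z,\C}\mid|e^{\sigma(X)}|<3\e,\ \sigma\in S\}$. For $X$ and $X+Y$ in the tube,
\begin{equation}\label{gronwall}
\|f(X+Y)\|\le e^{C\|Y\|}\|f(X)\|.
\end{equation}
The translates of $f$ by $\Lambda=\{Y\in\af_{Z,\C}\mid e^{\sigma(Y)}=1,\ \sigma\in S\}$ solve \eqref{ODE}, so they span a finite dimensional space $\mathcal S$. Taking commuting logarithms, extend the action of $\Lambda$ on $\mathcal S$ to a holomorphic representation $\varrho$ of $\af_{Z,\C}$. The map $\varphi\mapsto(\varrho(-X)\varphi)(X)$ is $\Lambda$-periodic in $X$. It is thus a holomorphic function $\mathcal H(x)\in\Hom(\mathcal S,E^*)$ on the punctured polydisc, and by \eqref{gronwall} it is meromorphic. After multiplying $\varrho$ by a monomial in $x$, we may assume that $\mathcal H(x)=\sum_{k\in\N_0^S}x^k\mathcal H_k$ is holomorphic on the polydisc.

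Let $X\in\log A_\e$, and let $Y$ run through a bounded set that parametrizes the torus $|e^{\sigma(Y)}|=2$, $\sigma\in S$. Since $\mathcal S$ has a basis of translates of $f$, \eqref{gronwall} gives
$$\big\|\mathcal H\big((e^{\sigma(Y)}x_\sigma)_\sigma\big)\varrho(X)\varphi\big\|=\|(\varrho(-Y)\varphi)(X+Y)\|\le C_\varphi\|f(X)\|.$$
By Cauchy's inequalities, $\|x^k\mathcal H_k\varrho(X)\varphi\|\le C_\varphi2^{-|k|}\|f(X)\|$. Now write $f(X)=\sum_kx^k\mathcal H_k\varrho(X)f$, and let $\varphi$ run through the components of $f$ in the generalized weight spaces of $\varrho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Let $v\in V$. Repeated use of \eqref{reduce} gives $m_{v,\eta}(aw\cdot z_0)=f(\log a)(e_v(x))$ for small $x$, with $e_v$ a holomorphic $E$-valued function near $0$. This proves \eqref{expansion}. It also shows that each term of \eqref{expansion} is a finite linear combination of components of the functions $x^kf_\mu$. By Lemma \ref{nocancel}, $\mathbf e(a)\le C\|f(\log a)\|$ on $A_\e$.

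For the converse, put $\Pc_{<\lambda}=\sum_{0\ne\gamma\in\N_0S}\Pc_{\lambda-\gamma}$. Differentiation of \eqref{expansion} gives
$$p_\lambda(Yv;\cdot)=-(\lambda(Y)+\partial_Y)p_\lambda(v;\cdot)\qquad(Y\in\af_Z).$$
So each $\Pc_\lambda$ is stable under derivatives and translations. For $Y\in\bar\nf$ the coefficient of $(Y+T_w(x(a))Y)v$ vanishes at $aw\cdot z_0$. Since $T_w(0)=0$, it follows that $p_\lambda(Yv;\cdot)\in\Pc_{<\lambda}$. Thus $p_\lambda$ induces a surjection
$$V/\bar\nf V\to(\Pc_\lambda+\Pc_{<\lambda})/\Pc_{<\lambda}$$
onto an $\af_Z$-module whose only possible weight is $-\lambda$. Hence $\Pc_\lambda\subset\Pc_{<\lambda}$ unless $\lambda\in\mathcal E_V$. By induction, $\Pc_\lambda$ is contained in the sum of the $\Pc_\mu$ with $\mu\in\mathcal E_V$ and $\lambda-\mu\in\N_0S$. Therefore $\|f_\lambda(\log a)\|\le C_\lambda\mathbf e(a)$ on $A_\e$. By Lemma \ref{nocancel}, $\|f\|$ is at most twice the sum of finitely many $\|f_\lambda\|$.

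We have shown that $\Phi(aw\cdot z_0)\asymp\mathbf e(a)$ on $A_\e$. By \eqref{sandwich} we may replace $\Phi$ by $\bw_\eta$. Finally, $A_Z^-$ is a translate of $A_\e$, and bounded translations change $\bw_\eta$ and $\mathbf e$ by bounded factors. This follows from Remark \ref{weight} and the translation invariance of the $\Pc_\lambda$.
\end{proof}

\begin{ex}
Let $G$ be semisimple, $H=K$, and $V$ the spherical principal series with parameter $0$. Then $\bw_\eta$ is comparable with Harish-Chandra's function $\Xi$. By \cite{Anker}, $\Xi(a)\asymp a^{-\rho}\prod_\alpha(1+\alpha(\log a))$ on $\overline{A^+}$, where $\alpha$ runs through the indivisible positive roots. So in real rank at least two, no choice of exponent and logarithmic power makes a bound of the form \eqref{old} two-sided.
\end{ex}

\section{Nilpotent conormal vectors}

From now on, except in Example \ref{counter}, we assume that $\theta(H)=H$. Put $\qf=\hf^\perp$ and $\vf=\sfr\cap\qf$. The connected group $H_\C$ with Lie algebra $\hf_\C$ is reductive and stable under $h\mapsto h^*$. Real parts in $\gf_\C$ are taken with respect to $\gf$. This section proves the following.

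\begin{prop}\label{nonchar}
Let $X_\ell\in\vf$ be unit vectors, let $t_\ell\ge t_0>0$, and let $\xi_\ell\in e^{t_\ell\ad X_\ell}\qf_\C$ with $\re\xi_\ell\in\R X_\ell$. If $\xi_\ell$ converges to a nilpotent matrix $\xi\in\sfr_\C$, then $\xi=0$.
\end{prop}

\subsection{Invariants}
Choose homogeneous generators $\psi_i$ of $\C[\qf_\C]^{H_\C}$, of degrees $d_i>0$, and put $\nu(\zeta)=\max_i|\psi_i(\zeta)|^{1/d_i}$.

\begin{lemma}\label{KN}
Let $\zeta\in\qf_\C$.
\begin{enumerate}
\item If $\zeta\ne0$ and $[\zeta,\zeta^*]\perp\hf$, then $\nu(\zeta)>0$.
\item If $\nu(\zeta)\le1$, there is $h\in H_\C$ with $\|\Ad(h)^{-1}\zeta\|\le c$ and $|h|\le c\log(2+\|\zeta\|)$, where $c$ does not depend on $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kempf and Ness \cite{KN}, the vectors with $[\zeta,\zeta^*]\perp\hf$ are those of minimal norm in their $H_\C$-orbits, and these orbits are closed. This gives (1). Such vectors form a closed cone, so they satisfy $\|\zeta\|\le c_0\nu(\zeta)$. Every orbit closure contains one. Hence the compact set $\{\nu(\zeta)\le1,\ \|\zeta\|\le R\}$ is covered by the open sets $\{\|\Ad(h)^{-1}\zeta\|<c_0+1\}$. Let $\beta(R)$ be the infimum of the numbers $\beta$ such that the $h$ with $\|h\|+\|h^{-1}\|\le\beta$ suffice. This function is finite, non-decreasing and semialgebraic, and so it is polynomially bounded. This gives (2).
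\end{proof}

\begin{lemma}\label{irred}
Let $\bb\subset\gf$ be a subalgebra and $\mathcal Y=\bb^\perp\cap\Ad(G)\sfr$. A polynomial that vanishes on a non-empty relatively open subset of $\mathcal Y$ vanishes on $\mathcal Y$.
\end{lemma}

\begin{proof}
We may take $G$ connected. Put $\cf_g=\bb^\perp\cap\Ad(g)\sfr$, and call $g$ regular if $\dim\cf_g$ has its minimal value $r$. The other elements form a proper analytic subset, which is stable under $\exp\bb$ on the left and $K$ on the right. As $\kappa$ is definite on $\cf_g$ and $\cf_g^\perp=\bb+\Ad(g)\kf$, the map
$$\bb\times\cf_g\times K\to G,\qquad(W,Y,k)\mapsto\exp(W)\exp(Y)gk,$$
is a submersion at $(0,0,1)$. Hence $\exp(Y)g$ is regular for some $Y\in\cf_g$, and by analyticity for a dense set of $Y\in\cf_g$. Since $Y\in\cf_{\exp(Y)g}$, the union of the $\cf_g$ with $g$ regular is dense in $\mathcal Y$. If $r=0$ we are done.

Otherwise write $\cf_g=\ker A_g$, with $A_g$ a positive semidefinite endomorphism of $\gf$ that depends analytically on $g$. Let $\Pi_g$ be the coefficient of $t^{r-1}$ in the adjugate of $t+A_g$. Its image is $\cf_g$ for regular $g$, and $0$ otherwise. So $(g,Y)\mapsto\Pi_gY$ is an analytic map from the connected manifold $G\times\gf$ onto a dense subset of $\mathcal Y$. The lemma follows.
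\end{proof}

Sphericity enters the proof of automatic continuity only through the next lemma. The passage to the limit in its proof is an analogue, for symbols, of the degeneration of invariant differential operators in \cite{DKKS}.

\begin{lemma}\label{unstable}
Let $g_\ell\in G$ and $\zeta_\ell\in\qf_\C$. If $\Ad(g_\ell)\zeta_\ell$ converges to a nilpotent matrix $\xi\in\sfr_\C$, then $\nu(\zeta_\ell)\to0$.
\end{lemma}

\begin{proof}
The character $Y\mapsto\tr(\ad Y|_\uf)$ of $\lf$ vanishes on $\mf$. It also vanishes on $\lf_H$, because $\gf/\hf\simeq\df\oplus\uf$ as an $\lf_H$-module, and the traces on $\gf/\hf$ and $\df$ are zero. It is therefore dual to an element $D_0\in\af_Z$. The eigenvalues of $\ad D_0$ on $\uf$ are positive.

Let $\pr\colon\gf\to\bar\uf+\df$ be the projection along $\lf_H+\uf$. For every $T$ it maps $\hf(T)^\perp$ isomorphically onto $\bar\uf+\df$. For $D\in\df$ there is a unique element $D_T\in(D+\uf)\cap\hf(T)^\perp$. Put
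$$\Psi_T(Y,D)=e^{\ad(Y+TY)}D_T\qquad(Y\in\bar\uf,\ D\in\df).$$
This lies in $\hf(T)^\perp$ if $\hf(T)$ is a subalgebra. The differential of $\pr\circ\Psi_0$ at $(0,D_0)$ is the invertible map $(Y,D)\mapsto[Y,D_0]+D$. So there are a compact set $\mathcal C\subset\bar\uf\times\df$ and an open ball $\mathcal O\subset\bar\uf+\df$ around $D_0$ such that
\begin{equation}\label{cover}
\pr\Psi_T(\mathcal C)\supset\mathcal O
\end{equation}
for all small $T$. Choose $\e$ so that this holds for $T=T_w(x)$ whenever $w\in\W$ and all $|x_\sigma|\le\e$.

Let $\psi$ be one of the $\psi_i$. It suffices to show that $\psi(\zeta_\ell)\to0$ along a subsequence. By (Z2) we may assume that $g_\ell=a_\ell w$ with $a_\ell\in A_\e$, provided we allow $\xi\in\Ad(g)\sfr_\C$ for some $g\in G$. We may also assume that $T_\ell=T_w(x(a_\ell))$ has a limit $T$. Then $\bb=\hf(T)$ is a subalgebra and $\xi\in\bb^\perp_\C$.

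Define polynomials $\psi^\ell$ on $\bar\uf+\df$ by $\psi^\ell(\pr\Ad(a_\ell w)\zeta)=\psi(\zeta)$ for $\zeta\in\qf$. By the $H$-invariance of $\psi$,
$$\psi^\ell(\pr\Psi_{T_\ell}(Y,D))=\psi(\Ad(a_\ell w)^{-1}D_{T_\ell})=:\bar\psi(D).$$
The homogeneous polynomial $\bar\psi$ does not depend on $\ell$, since $\Ad(a_\ell)^{-1}D_{T_\ell}$ is the unique element of $(D+\uf)\cap\Ad(w)\qf$. By \eqref{cover}, the $\psi^\ell$ are uniformly bounded on $\mathcal O$. Along a subsequence they converge to a polynomial $\psi^\infty$, and
$$\psi^\infty(\pr\Psi_T(Y,D))=\bar\psi(D),\qquad\psi(\zeta_\ell)\to\psi^\infty(\pr\xi).$$

The $\chi_j$ have no common zero in $\af_{Z,\C}\setminus\{0\}$, so $\C[\af_Z]$ is integral over their restrictions. Hence $\bar\psi^r+c_1\bar\psi^{r-1}+\dots+c_r=0$ on $\af_Z$, where the $c_i$ are polynomials in the $\chi_j$. By homogeneity we can take them without constant term. We claim that
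\begin{equation}\label{integral}
\psi^\infty(\pr X)^r+c_1(X)\psi^\infty(\pr X)^{r-1}+\dots+c_r(X)=0
\end{equation}
for all $X\in\mathcal Y=\bb^\perp\cap\Ad(G)\sfr$.

Suppose first that $\pr X\in\mathcal O$. Then $X=\Psi_T(Y,D)$ for some $(Y,D)$, and $D$ lies in the closure of the conjugacy class of $X$. So $c_i(X)=c_i(D)$, and $D$ has real eigenvalues, which forces $D\in\af_Z$. Thus \eqref{integral} holds for such $X$. These $X$ form an open subset of $\mathcal Y$. It contains $(D_0)_T$, since $D_0+\uf=\Ad(U)D_0$. Lemma \ref{irred} now proves the claim.

In particular \eqref{integral} holds on the real vector space $\bb^\perp\cap\Ad(g)\sfr$, and hence on its complexification, which contains $\xi$. As $c_i(\xi)=0$ for all $i$, we get $\psi^\infty(\pr\xi)=0$.
\end{proof}

\subsection{A convexity inequality}

\begin{lemma}\label{convex}
Let $X\in\vf$ be a unit vector, $t>0$ and $Y\in\gf$. Assume that $\zeta=e^{-t\ad X}(X+iY)$ lies in $\qf_\C$, and let $Y_\kf$ be the $\kf$-component of $Y$. Then
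$$1\le\|\Ad(h)^{-1}\zeta\|+\Big(1+\frac{|h|}t\Big)\|Y_\kf\|\qquad(h\in H_\C).$$
\end{lemma}

\begin{proof}
We work in $\GL(n,\C)/\mathrm U(n)$. Let $\zeta^\#$ be the Killing field of $\zeta$. Translated back to $o$ by $g^{-1}$, its value at $go$ is the Hermitian part of $\Ad(g)^{-1}\zeta$. Since $\qf_\C$ is stable under $H_\C$ and $*$, the field $\zeta^\#$ is normal to the totally geodesic submanifold $H_\C o$ at each of its points. Its length at $ho$ is at most $\|\Ad(h)^{-1}\zeta\|$.

The distance function $\rho$ to $H_\C o$ is convex. At $z=\exp(-tX)o$ it has the value $t$. Translated to $o$ by $\exp(tX)$, its gradient at $z$ is $-X$, and $\zeta^\#(z)$ is $X+iY_\kf$.

Let $\gamma\colon[0,1]\to\GL(n,\C)/\mathrm U(n)$ be the geodesic from $ho$ to $z$. Its speed is at most $t+|h|$. Put $b=(\rho\circ\gamma)'(1)$. By convexity $b\ge t$ and $b\ge(\rho\circ\gamma)'(0^+)$. The latter derivative is the length of the normal component of $\gamma'(0)$. The inner product of a Killing field with $\gamma'$ is constant along $\gamma$. Evaluating it at both ends, we find
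$$b-(t+|h|)\|Y_\kf\|\le|\langle\gamma',\zeta^\#\rangle|\le b\,\|\Ad(h)^{-1}\zeta\|.$$
Divide by $b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonchar}]
If $\re\xi=0$, then $\xi$ is semisimple and hence zero. Otherwise we can rescale so that $\xi_\ell=X_\ell+iY_\ell$. Put $\zeta_\ell=e^{-t_\ell\ad X_\ell}\xi_\ell$. Then $\|\zeta_\ell\|\le Ce^{2t_\ell}$, and $\nu(\zeta_\ell)\to0$ by Lemma \ref{unstable}. For large $\ell$, Lemma \ref{KN}(2) applied to $2c\zeta_\ell$ gives $h_\ell\in H_\C$ with $\|\Ad(h_\ell)^{-1}\zeta_\ell\|\le1/2$ and $|h_\ell|/t_\ell$ bounded. Since $(Y_\ell)_\kf\to0$, this contradicts Lemma \ref{convex}.
\end{proof}

\section{Automatic continuity}

\begin{theorem}\label{AC}
Let $G/H$ be real spherical with $\theta(H)=H$. Let $V$ be a Harish-Chandra module and $\Mc$ a finite dimensional $\hf$-module. Then every $\hf$-homomorphism $\eta\colon V\to\Mc$ extends continuously to $V^\infty$.
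\end{theorem}

We may assume that $\eta$ is surjective. The group $K_H=K\cap H$ is connected, so $\Mc$ is then an $(\hf,K_H)$-module, and hence an $H$-module. We give it a $K_H$-invariant norm. The proof constructs the matrix coefficients of $\eta$ as formal series, and shows that these converge, continue to all of $G$, and grow at most exponentially.

\subsection{The radial equations}
By Mostow's decomposition, $(k,X,W)\mapsto k\exp X\exp W$ is an analytic diffeomorphism from $K\times\vf\times(\hf\cap\sfr)$ onto $G$. Put $J_X=(e^{\ad X}-1)/\ad X$. Taking the differential at $(1,X,0)$, we can write each $Y\in\gf$ uniquely as
$$Y=k_X(Y)+J_Xb_X(Y)+e^{\ad X}h_X(Y),$$
with $k_X(Y)\in\kf$, $b_X(Y)\in\vf$ and $h_X(Y)\in\hf\cap\sfr$ analytic in $X\in\vf$.

For $v\in V$ consider the formal power series
$$f_v(X)=\eta(e^{-X}v)=\sum_{\ell\ge0}\frac{\eta((-X)^\ell v)}{\ell!}\qquad(X\in\vf).$$
The formal identities $\partial_Be^{-X}=-e^{-X}J_X(B)$ and $e^{-X}(e^{\ad X}W)=We^{-X}$ give
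\begin{equation}\label{radial}
f_{Yv}=f_{k_X(Y)v}-\partial_{b_X(Y)}f_v+h_X(Y)f_v.
\end{equation}
In addition,
\begin{equation}\label{equiv}
f_{kv}(\Ad(k)X)=kf_v(X)\qquad(k\in K_H).
\end{equation}

Let $E$ be any of the spaces $V_j$ from Section \ref{bounds}, and regard $f=(f_v)_{v\in E}$ as a series with values in $\Hom(E,\Mc)$. For $\zeta\in\vf_\C$ define $\xi_X(\zeta)\in\gf_\C$ by
$$\kappa(\xi_X(\zeta),Y)=\kappa(\zeta,b_X(Y))\qquad(Y\in\gf).$$
The linear map $\xi_X$ is real and injective, $\xi_X(X)=X$, and $\xi_0(\zeta)=\zeta$.

Let $u\in\U_j(\gf)$ have symbol $p$ in degree $j$. Then $(f_{uv})_{v\in E}$ is obtained from $f$ by a differential operator of order at most $j$ on $\vf$, with analytic matrix coefficients and with scalar symbol $(-1)^jp(\xi_X(\zeta))$ in degree $j$. This follows from \eqref{radial} by induction on $j$, since $Wuv=[W,u]v+uWv$ for $W\in\kf$. As $u_j$ preserves $E$, we obtain equations
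\begin{equation}\label{eq1}
\Dc_jf=0\qquad(1\le j\le n)
\end{equation}
of order $j$ with principal symbols $\chi_j(\xi_X(\zeta))$. From \eqref{equiv} we obtain
\begin{equation}\label{eq2}
\partial_{[W,X]}f=W\cdot f\qquad(W\in\hf\cap\kf),
\end{equation}
with principal symbols $\kappa(\zeta,[W,X])$.

Call $\zeta$ \emph{characteristic} at $X$ if all these symbols vanish. In that case $\xi_X(\zeta)$ is nilpotent. By definition it is orthogonal to $\kf$ and to $e^{\ad X}(\hf\cap\sfr)$. It is also orthogonal to $e^{\ad X}W=W+J_X[X,W]$ for $W\in\hf\cap\kf$. So it lies in $\sfr_\C\cap e^{\ad X}\qf_\C$. Proposition \ref{nonchar}, for a constant sequence, now gives:
\begin{equation}\label{NC}
\text{if $\zeta$ is characteristic at $X\ne0$ and $\re\zeta\in\R X$, then $\zeta=0$.}
\end{equation}

For a polynomial $p$ we denote by $p(\partial)$ the constant coefficient operator that multiplies $e^{\kappa(\zeta,\cdot)}$ by $p(\zeta)$.

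\subsection{Convergence}
The next argument is a version for systems of a criterion of Kashiwara, Kawai and Sj\"ostrand \cite{KKSj}.

\begin{lemma}
The series $f$ converges near $0$.
\end{lemma}

\begin{proof}
Give polynomials the supremum norm on the unit ball of $\vf_\C$. We claim that there is $c>0$ such that
\begin{equation}\label{coercive}
\max_j\ell^{-j}\|\chi_j(\partial)\varphi\|\ge c\|\varphi\|
\end{equation}
for all homogeneous polynomial solutions $\varphi$ of \eqref{eq2} of sufficiently large degree $\ell$.

Otherwise there are such $\varphi_\ell$ of norm $1$, for a sequence of degrees $\ell\to\infty$, for which the left side tends to $0$. Let the norm be attained at the unit vector $x_\ell$, and assume $x_\ell\to x$. Then
$$\|\varphi_\ell(x_\ell+y/\ell)\|\le\|x_\ell+y/\ell\|^\ell\le\exp\big(\re\kappa(\bar x_\ell,y)+\|y\|^2/2\ell\big).$$
By the theorems of Montel and Liouville, a subsequence of the functions $y\mapsto\varphi_\ell(x_\ell+y/\ell)$ converges to $e^{\kappa(\bar x,y)}$ times a unit vector. It follows that $\chi_j(\bar x)=0$ for all $j$, and from \eqref{eq2} that $\kappa(\bar x,[W,x])=0$ for $W\in\hf\cap\kf$. Since $[x,\bar x]\in\kf_\C$, the vector $\zeta=\bar x$ satisfies $[\zeta,\zeta^*]\perp\hf$. So $\nu(\zeta)>0$ by Lemma \ref{KN}. But $\zeta$ is nilpotent, so $\nu(\zeta)=0$ by Lemma \ref{unstable}. This proves \eqref{coercive}.

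Expand $\Dc_j=\chi_j(\partial)+\sum_{r\ge1}\sum_{|\beta|\le j}a_{\beta,r}\partial^\beta$, where $a_{\beta,r}$ is homogeneous of degree $r+|\beta|-j$ and $\|a_{\beta,r}\|\le CR^r$. Let $f_\ell$ be the homogeneous part of $f$ of degree $\ell$. Cauchy's inequalities give $\|\partial^\beta f_{\ell-r}\|\le(e\ell)^{|\beta|}\|f_{\ell-r}\|$. The part of degree $\ell-j$ in \eqref{eq1}, together with \eqref{coercive}, therefore yields
$$\|f_\ell\|\le C\sum_{r=1}^\ell R^r\|f_{\ell-r}\|$$
for large $\ell$. Hence $\|f_\ell\|=O\big((1+C)^\ell R^\ell\big)$.
\end{proof}

\subsection{Analytic continuation}
We use Zerner's theorem \cite[Thm.~9.4.7]{Hor}. Consider a domain $\{\rho<0\}$ in a complex vector space, with $d\rho\neq 0$ on its smooth boundary, and a differential equation with holomorphic coefficients near a boundary point $p$. If the principal symbol does not vanish at $\partial\rho(p)$, then holomorphic solutions in the domain extend across $p$. The proof, by the Cauchy--Kovalevskaya theorem, is the same for matrix coefficients with scalar principal symbol.

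\begin{lemma}
The function $f$ extends analytically to $\vf$.
\end{lemma}

\begin{proof}
Write points of $\vf_\C$ as $X+iY$. Let $f$ converge on the ball of radius $2\delta$, and let $R>\delta$. By \eqref{NC} and compactness there is $0<\e<\delta$ with the following properties. The coefficients of \eqref{eq1} are holomorphic near $\{\|X\|\le R,\ \|Y\|\le\e\}$. At the points of this set with $\|X\|\ge\delta$, no $\zeta\ne0$ with $\re\zeta\in\R X$ is characteristic.

Consider the ellipsoids
$$\mathcal O_s=\{s^{-2}\|X\|^2+\e^{-2}\|Y\|^2<1\}\qquad(\delta\le s\le R).$$
The function $f$ is holomorphic on $\mathcal O_\delta$. Suppose that it extends to $\mathcal O_s$. Boundary points with $\|X\|<\delta$ lie in the ball of convergence. At the other boundary points, the holomorphic differential $s^{-2}X-i\e^{-2}Y$ of the defining function is not characteristic. So Zerner's theorem applies there to one of the equations \eqref{eq1}, \eqref{eq2}. As $\mathcal O_s$ is convex, the local extensions patch together on a neighborhood of its closure. Hence $f$ extends to $\mathcal O_R$, and $R$ was arbitrary.
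\end{proof}

Thus all $f_v$, $v\in V$, are analytic on $\vf$, and \eqref{radial} and \eqref{equiv} hold everywhere. By \eqref{equiv},
$$m_v(k\exp(X)h)=h^{-1}f_{k^{-1}v}(X)\qquad(k\in K,\ X\in\vf,\ h\in H)$$
is a well-defined analytic function $G\to\Mc$, and $m_v(1)=\eta(v)$. Equation \eqref{radial} says that $m_{Yv}=L_Ym_v$ on $\exp\vf$. By equivariance this holds on $G$. So $v\mapsto m_v$ is a $(\gf,K)$-map, and $F=(m_v)_{v\in E}$ satisfies \eqref{system}.

\subsection{Moderate growth}
If $g=k\exp X\exp W$ in Mostow's decomposition, then $\|X\|$ is the distance from $g^{-1}o$ to the convex set $Ho\subset G/K$, and $\exp(-W)o$ is the nearest point. The nearest point projection does not increase distances. Hence $\|X\|\le|g|$ and $\|W\|\le|g|$. The next lemma therefore gives $\|F(g)\|\le Ce^{\tau|g|}$ for some $\tau$. Lemma \ref{CW}, applied to the coordinates of $m_v$, then completes the proof of Theorem \ref{AC}.

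\begin{lemma}
The function $\mu(t)=\max\{\|f(X)\|\mid X\in\vf,\ \|X\|\le t\}$ grows at most exponentially.
\end{lemma}

\begin{proof}
Let $X\in\vf$ be a unit vector, $t\ge1$ and $Y\in\gf$ small. Write $\exp Y\exp tX=k\exp X'\exp W$. The contraction property gives $\|W\|\le|\exp Y|\le\|Y\|$. The first variation of distance gives
$$\|X'\|\le|\exp Y\exp X|+t-1\le t+\kappa(X,Y)+C\|Y\|^2.$$
Therefore
\begin{equation}\label{shift}
\|F(\exp Y\exp tX)\|\le e^{C\|Y\|}\mu\big(t+\kappa(X,Y)+C\|Y\|^2\big).
\end{equation}

Suppose that the lemma is false. For large $\ell$ let $t_\ell$ be the smallest $t$ with $\mu(t)=2^\ell$, and put $\delta_\ell=t_\ell-t_{\ell-1}$. Then $\liminf\delta_\ell=0$ and $\sum\delta_\ell=\infty$. Starting from a small $\delta_\ell$, the inequality $\delta_{\ell+1}<\delta_\ell/2$ cannot persist forever. So there is a subsequence along which $\delta_\ell\to0$ and $\delta_{\ell+1}\ge\delta_\ell/2$. Choose unit vectors $X_\ell\in\vf$ with $\|f(t_\ell X_\ell)\|=2^\ell$. We may assume that $X_\ell\to X$, and that $e^{t_\ell\ad X_\ell}\hf$ has a limit $\bb$ in the Grassmannian. Put
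$$\varphi_\ell(Y)=2^{-\ell}F(\exp(\delta_\ell Y)\exp(t_\ell X_\ell))\qquad(Y\in\gf).$$
Then $\|\varphi_\ell(0)\|=1$. By \eqref{shift} we have, locally uniformly, $\limsup\|\varphi_\ell(Y)\|\le2$ for $\kappa(X,Y)<1/2$, and $\limsup\|\varphi_\ell(Y)\|\le1/2$ for $\kappa(X,Y)<-1$.

In the coordinate $Y$, left or right invariant vector fields multiplied by $\delta_\ell$ converge smoothly to constant fields. We apply interior estimates to the rescaled equation $L_\Delta F=F\circ\Delta$. A subsequence of $\varphi_\ell$ then converges smoothly on the half-space $\kappa(X,Y)<1/2$. The limit $\varphi$ is bounded and not constant.

By \eqref{system}, $\chi_j(\partial)\varphi=0$ for all $j$, and $\varphi$ is constant in the directions of $\kf$. It is also constant in the directions of $\bb$. To see this, note that for $W\in\hf$ the function $t\mapsto\|e^{t\ad X_\ell}W\|^2$ is convex, with derivative $2\kappa(X_\ell,[W,{}^tW])=0$ at $0$. So every element of $\bb$ is a limit of elements $e^{t_\ell\ad X_\ell}W_\ell$ with $W_\ell\in\hf$ bounded. Since $F(gh)=h^{-1}F(g)$, the corresponding rescaled derivatives of $\varphi_\ell$ are $O(\delta_\ell)$.

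We may thus regard $\varphi$ as a function on a half-space in $\cf=\sfr\cap\bb^\perp$, the orthogonal complement of $\kf+\bb$. Note that $X\in\cf$, and write $\cf=\R X\oplus\cf'$ orthogonally. Let $0\ne\zeta_0\in\cf'$. It is a limit of elements of $e^{t_\ell\ad X_\ell}\qf$. By Proposition \ref{nonchar}, neither of the two elements $\pm\|\zeta_0\|X+i\zeta_0$ is nilpotent. Choose a linear combination $p$ of the $\chi_j$ that vanishes at neither.

For $\zeta\in\cf'_\C$, the product $p(sX+\zeta)p(-sX+\zeta)$ is even in $s$. Modulo $\chi_2(sX+\zeta)=s^2+\kappa(\zeta,\zeta)$, it is therefore equal to a polynomial $r(\zeta)$. Then $r(\partial)\varphi=0$ and $r(i\zeta_0)\ne0$. As $\zeta_0$ was arbitrary, the Fourier transform of the bounded function $\varphi(sX+\,\cdot\,)$ on $\cf'$ is supported at $0$, for each $s<1/2$. So $\varphi$ depends only on $s$. Now $\chi_2(\partial)\varphi=0$ makes $\varphi$ affine in $s$, and boundedness makes it constant. This is a contradiction.
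\end{proof}

\subsection{Consequences}

\begin{cor}
Let $Z=G/H$ be real spherical with $\theta(H)=H$. Then $V/\hf V$ is finite dimensional, and Theorems \ref{domination} and \ref{exact} hold for all $\eta\in(V/\hf V)^*$. Every $K$-finite and $\Zc(\gf)$-finite function $\varphi\in C^\infty(Z)$ is a generalized matrix coefficient, and so satisfies these bounds.
\end{cor}

\begin{proof}
Only the last assertion needs comment. By Harish-Chandra's admissibility theorem, $\varphi$ generates a Harish-Chandra module. Evaluation at $z_0$ is an $\hf$-invariant functional $\eta$ on it, which is continuous by Theorem \ref{AC}. The analytic functions $\varphi$ and $m_{\varphi,\eta}$ have the same derivatives along $K\cdot z_0$, so they are equal.
\end{proof}

\begin{ex}[Gross--Prasad spaces]
Let $(G_0,H_0)$ be one of the pairs $(\GL(m+1,\mathbb F),\GL(m,\mathbb F))$ with $\mathbb F=\R,\C$, $(\mathrm U(p,q+1),\mathrm U(p,q))$ or $(\mathrm{SO}(p,q+1),\mathrm{SO}(p,q))$, with the standard maximal compact subgroups. Let $V$ and $V'$ be irreducible Harish-Chandra modules for $G_0$ and $H_0$. Apply Theorem \ref{AC} to the diagonal of $\hf_0$ in $\gf_0\times\hf_0$. Then the multiplicity one theorem of Sun and Zhu \cite{SZ}, which concerns continuous functionals, yields the algebraic statement
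$$\dim\Hom_{\hf_0,K_{H_0}}(V\otimes V',\C)\le1.$$
\end{ex}

\subsection{Non-reductive subgroups}

\begin{ex}\label{counter}
Let $G=\SL(2,\R)^3$ act on $\mathbb P^1(\C)^3$. Let $H$ be the connected subgroup that acts by
$$z_j\mapsto tz_j+x_j\qquad(t>0,\ x_j\in\R,\ x_1+x_2+x_3=0).$$
It has an open orbit on $G/P=\mathbb P^1(\R)^3$, so $G/H$ is real spherical. We claim that \eqref{I3} fails for every maximal compact subgroup $K$.

The group $K$ is the stabilizer of a point $p=(p_1,p_2,p_3)$ with non-real coordinates, and any $p_j$ may be replaced by $\bar p_j$. Give one imaginary part of least absolute value the negative sign, and the other two the positive sign. Then $z_1+z_2+z_3$ does not vanish at $p$, but it has zeros on $Gp$, which is a product of one lower and two upper half-planes.

Let $V$ be the space of linear functionals on germs of holomorphic $3$-forms at $p$ that depend only on a finite jet. This is a Verma module, generated by the evaluation $v$ at $p$, and a Harish-Chandra module. The $H$-invariant form
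$$(z_1+z_2+z_3)^{-3}\,dz_1\wedge dz_2\wedge dz_3$$
defines an $\hf$-invariant functional $\eta$ on $V$. Suppose that $\eta$ is continuous. Then $m_{v,\eta}$ is analytic on $G$. Comparing Taylor series at $1$, we find
$$m_{v,\eta}(g)\Big(\sum_j(g^{-1}p)_j\Big)^3=c(g)\qquad(g\in G),$$
where $c(g)\ne0$ is the Jacobian of $g^{-1}$ at $p$. But the left side has zeros, a contradiction.
\end{ex}

\begin{rmk}
The same argument with $(z_1-z_2)^{-2}dz_1\wedge dz_2$, for the diagonal in $\SL(2,\R)^2$ and $p_1\ne p_2$ in the upper half-plane, shows that the compatibility of $K$ with a reductive $H$ is also needed in Theorem \ref{AC}.
\end{rmk}

\end{document}
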